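\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{Th}{Theorem}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{nt}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\p}{\mathcal{P}}
\newcommand{\el}{\mathcal{L}}
\newcommand{\Li}{\mathop{\rm Li}\nolimits}
\newcommand{\Cl}{\mathop{\rm Cl}\nolimits}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\ord}{\mathop{\rm ord}\nolimits}
\newcommand{\lcm}{\mathop{\rm lcm}\nolimits}
\newcommand{\re}{\mathop{\rm Re}\nolimits}
\newcommand{\im}{\mathop{\rm Im}\nolimits}
\newcommand{\lto}{\longrightarrow}

\begin{document}

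\title{Discontinuous invariants of foliations: the holomorphic case and the real analytic case in even codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the discontinuous invariants of S.~Morita are non-trivial in all degrees for the Bott class of transversely holomorphic foliations of any codimension, and for the Godbillon--Vey class of real analytic foliations of any even codimension. The invariants are detected by transversely projective foliations of closed manifolds whose holonomy is defined over cyclotomic fields.
\end{abstract}

\section{Introduction}

Our aim is to show that certain discontinuous characteristic classes of foliations do not vanish. Let $X$ be a space and $\gamma \in H^p(X,\R)$, where $p$ is odd. The usual square of $\gamma$ is zero. But if we regard $\R$ as a vector space over $\Q$, then the cup product of $k$ copies of $\gamma$ has coefficients in $\R^{\otimes k}$, and it gives a homomorphism
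\begin{equation} \label{disc}
\gamma^k \; : \; H_{pk}(X,\Q) \lto \Lambda^k \R .
\end{equation}
Here and below tensor and exterior powers of $\R$ are taken over $\Q$. When $\gamma$ is a secondary class of foliations, the maps~\eqref{disc} are the {\em discontinuous invariants}. They were introduced by S.~Morita~\cite{Mo}, who raised the problem of their non-triviality on Haefliger's classifying spaces~\cite{Ha}.

Consider a foliation of codimension $n \ge 1$, real or transversely holomorphic, with trivialized normal bundle. The trivialization gives a transverse $n$-form $\Omega$, and $d\Omega = \eta \wedge \Omega$ for some $1$-form $\eta$ (see~\cite{Bt}). We study two cases.
\begin{itemize}
\item[(C)] The foliation is transversely holomorphic of complex codimension $n$, and $\gamma$ is the imaginary part of the Bott class $(2\pi i)^{-n-1} [\eta \wedge (d\eta)^n]$.
\item[(R)] The foliation is real analytic of even codimension $n$, and $\gamma$ is the Godbillon--Vey class $[\eta \wedge (d\eta)^n]$.
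\end{itemize}
In both cases $\gamma$ comes from a class of degree $2n+1$ on the corresponding classifying space $B\overline{\Gamma}$.

Theorem~\ref{th1} solves the non-triviality problem in these two cases. We find an infinite-dimensional $\Q$-subspace $V \subset \R$ such that for every $k \ge 1$ the image of
$$
\gamma^k \; : \; H_{(2n+1)k}(B\overline{\Gamma},\Q) \lto \Lambda^k \R
$$
contains $\Lambda^k V$. Up to a constant factor, $V$ is spanned by the real or the imaginary parts, according to the parity of $n$, of the values of the polylogarithm $\Li_{n+1}$ at roots of unity. As a consequence, the discrete group of real analytic diffeomorphisms of an even-dimensional sphere has non-zero rational homology in infinitely many degrees (corollary~\ref{cor}). We do not prove that $\gamma^k$ is surjective, and real foliations of odd codimension, in particular of codimension one, are not covered.

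A product of $k$ foliated manifolds has codimension $kn$, and in the analytic categories there are no commuting transformations with disjoint supports. So the usual ways to multiply cycles are not available. We multiply cycles in the stable group $SL(F)$ of a number field $F$, and a theorem of A.~Borel and J.~Yang~\cite{BY} brings the product back to $SL_{n+1}(F)$. It is then necessary to know that the Borel regulator takes arbitrarily many linearly independent values. We know no published proof of this, and we prove it by methods of transcendental number theory.

In \S~\ref{sec2} we collect formulas for polylogarithms and for the Hurwitz zeta function. In \S~\ref{sec3} we recall the Borel classes and construct the product cycles (proposition~\ref{cycles}). In \S~\ref{sec4} we prove two lemmas, which are applied in \S~\ref{sec5} to the values of polylogarithms (proposition~\ref{infdim}). In \S~\ref{sec6} we construct the foliations, calculate their classes (proposition~\ref{class}) and prove theorem~\ref{th1}.

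\section{Some formulas for polylogarithms} \label{sec2}

We fix an integer $w \ge 2$. For a root of unity $\varepsilon$ and for $\re z > 0$ we put
$$
\Li_w(\varepsilon) = \sum_{m \ge 1} \frac{\varepsilon^m}{m^w} , \qquad
\Cl_w(\varepsilon) = \re \left( i^{1-w} \Li_w(\varepsilon) \right) , \qquad
\zeta(w,z) = \sum_{m \ge 0} \frac{1}{(z+m)^w} .
$$
Let $\el_w \subset \R$ be the $\Q$-span of all the numbers $\Cl_w(\varepsilon)$. The Fourier expansion of the Bernoulli polynomials gives
\begin{equation} \label{bern}
\im \left( i^{1-w} \Li_w(\varepsilon) \right) \in \Q \, \pi^w .
\end{equation}
Directly from the definitions, for integers $1 \le a \le N$ we have
\begin{equation} \label{hur}
\zeta(w,a/N) = N^{w-1} \sum_{\varepsilon^N = 1} \varepsilon^{-a} \Li_w(\varepsilon) , \qquad
\zeta(w,z+1) = \zeta(w,z) - z^{-w} .
\end{equation}

\begin{lemma} \label{denom}
Let $\beta = a/N$ be a fraction in lowest terms with $0 < \beta < 2$, and let $J \ge 1$. The numbers $(\beta+m)^{-w}$, $0 \le m < J$, have a common denominator not exceeding $\left( (J+1)(4N^2)^J \right)^w$.
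\end{lemma}
\begin{proof}
Let $A$ be the product and $B$ the least common multiple of the integers $a + Nm$, $0 \le m < J$. These integers are prime to $N$. Let $p \nmid N$ be a prime. Each power $p^e$ divides at least $\lfloor J/p^e \rfloor$ of them. Hence
$$
\ord_p A \ge \ord_p J! + \# \{ e \; : \; p^e > J , \ p^e \mid B \} .
$$
For $p \mid N$ we have $\ord_p J! \le \ord_p N^J$. Therefore $B$ divides the integer $\lcm(1,\ldots,J) \, N^J A / J!$. Now we use $A \le N^J (J+1)!$ and $\lcm(1,\ldots,J) \le 4^J$.
\end{proof}

\section{Recollections on the Borel classes} \label{sec3}

A group is regarded as discrete unless we write $H^*_{ct}$ for its continuous cohomology.

Let $\omega = g^{-1}dg$ be the Maurer--Cartan form of $SL_m(\C)$. For $j \ge 2$ we consider the closed form $\Phi_j = i^{1-j} \tr (\omega^{2j-1})$. Let $\mathfrak{g}$ be $\mathfrak{sl}_m(\C)$ regarded as a real Lie algebra, and let $U = SU(m)$. By the van Est theorem, $H^*_{ct}(SL_m(\C),\R) = H^*(\mathfrak{g},U;\R)$. This algebra embeds into $H^*(\mathfrak{g},\R)$, and
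\begin{equation} \label{ctC}
H^*_{ct}(SL_m(\C),\R) = \Lambda(b_2, b_3, \ldots, b_m) ,
\end{equation}
where $b_j$ has degree $2j-1$ and is mapped to $[\re \Phi_j]$. Indeed, the compact dual of the pair $(SL_m(\C),U)$ is $(U \times U, U)$, through the map $X \mapsto (X, -\overline{X}{}^{\,t})$ on $\mathfrak g$. The projection $(g,h) \mapsto gh^{-1}$ has a section, and it pulls a primitive class $x$ of $U$ back to $x \otimes 1 - 1 \otimes x$. For $x = [\Phi_j]$ this is the class of $\Phi_j + \overline{\Phi}_j$.

Thus $b_j$ is a non-zero real multiple of the Borel class. The classes $b_j$ are compatible with the embeddings $SL_m \subset SL_{m+1}$ (we have $b_j = 0$ for $j > m$), and they are additive with respect to the block sum of matrices. Complex conjugation multiplies $b_j$ by $(-1)^{j-1}$. For odd $m$, restriction to real matrices gives (see~\cite{Bo})
\begin{equation} \label{ctR}
H^*_{ct}(SL_m(\R),\R) = \Lambda(b_3, b_5, \ldots, b_m) .
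\end{equation}

Let $F \subset \C$ be a number field. The class $b_w$ and the Hurewicz map define the regulator $b_w : K_{2w-1}(F) \otimes \Q \to \R$. We denote its image by $R_w(F)$. We will use two known results.
\begin{itemize}
\item (Borel and Yang~\cite{BY}.) For every $m \ge 2$ the restriction map
$$
H^*_{ct}(SL_m(F \otimes_{\Q} \R),\R) \lto H^*(SL_m(F),\R)
$$
is an isomorphism.
\item (Beilinson~\cite{Be}, see also~\cite{HW}.) For a root of unity $\varepsilon \ne 1$ there is an element of $K_{2w-1}(\Q(\varepsilon)) \otimes \Q$ whose Beilinson regulator is the class of $\Li_w(\varepsilon)$ in $\C/(2\pi i)^w \R$. The regulators of Beilinson and Borel differ by a non-zero constant factor (see~\cite{Bu}).
\end{itemize}
The number $\Li_w(1)$ is a rational multiple of $\Li_w(-1)$. So the second result gives a constant $c_w \in \R^*$, depending only on $w$, such that
\begin{equation} \label{beil}
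c_w \el_w \; \subset \; \bigcup_{N \ge 3} R_w(\Q(\mu_N)) .
\end{equation}
For odd $w$ the field $\Q(\mu_N)$ can be replaced here by its maximal real subfield. Indeed, the transfer of an element $x$ to this subfield has the regulator $b_w(x + \overline{x}) = 2 b_w(x)$.

\begin{prop} \label{cycles}
Suppose that $F$ is totally imaginary, or that $F$ is totally real and $w$ is odd. For any $r_1, \ldots, r_k \in R_w(F)$ there is an element $z \in H_{(2w-1)k}(SL_w(F),\Q)$ such that
$$
b_w^k(z) = r_1 \wedge \ldots \wedge r_k \; \in \; \Lambda^k \R .
$$
\end{prop}
\begin{proof}
By the theorem of Borel and Yang and formulas~\eqref{ctC} and~\eqref{ctR}, $H^*(SL(F),\R)$ is the exterior algebra on classes $b_{j,v}$. Here $v$ runs over the archimedean places of $F$, and $j \ge 2$, with $j$ odd in the totally real case. For the same reason, the kernel of the restriction to $SL_w(F)$ is the ideal generated by the $b_{j,v}$ with $j > w$.

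The block sum makes $H_*(SL(F),\Q)$ a Hopf algebra. Let $x_1, \ldots, x_k$ be the Hurewicz images of elements with regulators $r_1, \ldots, r_k$, and let $x = x_1 \cdots x_k$. The elements $x_i$ are primitive. Therefore the coproduct of $x$ is $\sum_I \pm \, x_I \otimes x_{I^c}$, where $I \subset \{1,\ldots,k\}$ and $x_I = \prod_{i \in I} x_i$. Since $b_{j,v}$ is additive, it vanishes on $x_I$ unless $|I| = 1$ and $j = w$.

It follows that the above ideal vanishes on $x$. Hence $x$ is the image of an element $z' \in H_*(SL_w(F),\Q)$. Iterating the coproduct, we obtain
$$
b_w^k(z') = \pm \sum_{\tau \in S_k} {\rm sgn}(\tau) \, r_{\tau(1)} \wedge \ldots \wedge r_{\tau(k)} = \pm \, k! \; r_1 \wedge \ldots \wedge r_k .
$$
We take $z = \pm z'/k!$.
\end{proof}

\section{Two auxiliary lemmas} \label{sec4}

The first lemma plays the role of Shidlovskii's lemma (see~\cite{Sh}) for a system of difference equations. Its proof is a standard argument of difference Galois theory (compare~\cite{HS}).

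We fix $s \ge 1$ and put $u_i(z) = (z + i/s)^{-w}$ for $0 \le i < s$. Let $\sigma$ be the automorphism of the field $\F = \C(z, X_0, \ldots, X_{s-1})$ over $\C$ given by $\sigma(z) = z+1$ and $\sigma(X_i) = X_i - u_i(z)$. In vector notation,
\begin{equation} \label{shift}
(\sigma^J P)(z,X) = P \Big( z+J , \; X - \sum_{0 \le m < J} u(z+m) \Big) .
\end{equation}
For $I \subset \{0,\ldots,s-1\}$ we write $X_I = \prod_{i \in I} X_i$ and $\partial_I = \prod_{i \in I} \partial_i$, where $\partial_i = \partial/\partial X_i$. Let $\M$ be the $\C(z)$-span of all the $X_I$, and $\M_e$ the span of those with $|I| \le e$. Both spaces are stable under $\sigma$.

\begin{lemma} \label{module}
Let $\N \subset \M$ be a $\C(z)$-subspace with $\sigma \N \subset \N$.
\begin{enumerate}
\item If $\N \ne 0$, then $1 \in \N$.
\item If $\dim \M/\N < 2^{s-e}$, then $\M_e \subset \N$.
\end{enumerate}
\end{lemma}
\begin{proof}
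We first show that $\F^{\sigma} = \C$. We write an invariant element as $P/P'$, where $P, P' \in \C(z)[X]$ are coprime and the leading coefficient of $P'$ in the graded lexicographic order is $1$. This representation is unique, and $\sigma$ preserves the conditions imposed on it. Hence $P$ and $P'$ are invariant.

Suppose that an invariant polynomial $P$ has degree $D \ge 1$ in $X$, and denote its homogeneous parts by $P_j$. Then $P_D$ does not depend on $z$, and
$$
P_{D-1}(z+1,X) - P_{D-1}(z,X) = \sum_i u_i(z) \, \partial_i P_D(X) .
$$
We take the partial fraction expansion in $z$ and add the coefficients of $(z-z_0)^{-w}$ over all $z_0 \in -i/s + \Z$. The left-hand side gives $0$, and the right-hand side gives $\partial_i P_D$. So $\partial_i P_D = 0$ for all $i$, a contradiction. Thus $\F^{\sigma} = \C(z)^{\sigma} = \C$.

Next we show that $\partial_i \N \subset \N$. Take new variables $Y_i$. The map $f \otimes P \mapsto f \cdot P(z, X+Y)$ is an isomorphism from $\F \otimes_{\C(z)} \M$ onto $\bigoplus_I \F \, Y_I$. Let $\N'$ be the image of $\F \otimes \N$. It is stable under the action of $\sigma$ on the coefficients of the $Y_I$. So its basis in reduced echelon form is invariant, and therefore has coefficients in $\C$. Hence $\N'$ is stable under $\partial_i$. For $P \in \N$ this gives $(\partial_i P)(z,X+Y) \in \N'$, that is, $\partial_i P \in \N$.

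If $0 \ne P \in \N$ and $X_I$ is a monomial of the highest degree in $P$, then $\partial_I P$ is a non-zero element of $\C(z)$. This proves the first statement.

Suppose that $X_I \notin \N$ and $|I| \le e$. We choose a linear functional $\varphi$ on $\M$ with $\varphi(\N) = 0$ and $\varphi(X_I) \ne 0$. The functionals $\varphi \circ \partial_J$, where $J \subset I^c$, vanish on $\N$. They are linearly independent, because the matrix $\varphi(\partial_J X_{I \cup J'})$, where $J, J' \subset I^c$, is triangular with diagonal entries $\varphi(X_I)$. Hence $\dim \M/\N \ge 2^{s-e}$. This proves the second statement.
\end{proof}

The second lemma consists of two applications of Siegel's determinant argument, first over a number field and then over $\Q$. By the {\em size} of an algebraic integer, or of a vector of algebraic integers, we mean the largest absolute value of all the conjugates.

\begin{lemma} \label{forms}
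Let $K \subset \C$ be a Galois extension of $\Q$ of degree at most $\delta$. Let $\xi \in \C^D$ be a vector with $\xi_1 = 1$ whose coordinates span a space of dimension at most $m$ over $K$. Let $E$ be the space of rational linear forms in the first $D' \ge 1$ coordinates $x_1, \ldots, x_{D'}$. Let $r \ge 1$, $h > 0$ and
\begin{equation} \label{tau}
\tau_1 > \delta m h + r(m+1)h , \qquad \tau_2 > r(m+1)h .
\end{equation}
Then for all sufficiently large $L$ there are no sets $\A_1$, $\A_2$ of linear forms on $\C^D$ with the following properties.
\begin{enumerate}
\item The coefficients of every $\ell \in \A_{\nu}$ are integers of absolute value at most $2^{hL}$, and $|\ell(\xi)| \le 2^{-\tau_{\nu} L}$ $(\nu = 1,2)$.
\item The intersection of $E$ with the span of $\A_1$ has codimension at most $r$ in $E$.
\item We have $\A_2 \subset E$, and the span of $\A_2$ contains $x_1$.
\end{enumerate}
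\end{lemma}
\begin{proof}
Suppose that such sets exist. The constants implied by $O(\cdot)$ will not depend on $L$. We write $\xi = Ty$, where $y \in \C^m$ and $T$ is a matrix over the ring of integers $\oo_K$. The forms $\ell \circ T$, $\ell \in \A_1$, have coefficients of size $O(2^{hL})$. Let $t \le m$ be their rank and $Z \subset \C^m$ their common kernel. We choose a non-zero minor $\Delta$ of order $t$ (with $\Delta = 1$ if $t = 0$). Its norm is a non-zero integer, so $1/|\Delta| = O(2^{(\delta-1)thL})$.

By Cramer's rule, $Z$ has a basis of vectors from $\oo_K^m$ of size $O(2^{mhL})$. By the same rule we can change the $t$ coordinates of $y$ which correspond to $\Delta$ so as to obtain a vector $y' \in Z$ with
$$
|y' - y| = O(\epsilon) , \qquad \epsilon = 2^{(\delta m h - \tau_1)L} .
$$

Let ${\rm pr} : \C^D \to \C^{D'}$ be the projection. We apply ${\rm pr} \circ T$ to the basis of $Z$ and take all the Galois conjugates of the resulting vectors. We obtain a set $\Sigma$ of vectors of size $O(2^{mhL})$, and its span $W \subset \C^{D'}$ is defined over $\Q$. A form from $E$ which lies in the span of $\A_1$ is rational and vanishes on ${\rm pr}(TZ)$. Hence it vanishes on $W$, and so $\dim W \le r$. The vector $\xi' = {\rm pr}(Ty')$ lies in $W$ and differs from ${\rm pr}(\xi)$ by $O(\epsilon)$. In particular, $|\xi'_1| \ge 1/2$ for large $L$.

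We choose forms $\ell_1, \ldots, \ell_{t'} \in \A_2$ whose restrictions to $W$ are a basis of the span of all such restrictions. Then $1 \le t' \le r$, and on $W$ we have $x_1 = \sum_i c_i \ell_i$ with unique coefficients $c_i$. They are rational, since $W$ is defined over $\Q$. We evaluate this identity on $t'$ suitable vectors from $\Sigma$. Cramer's rule gives $c_i = \Delta_i/\Delta_0$, where $\Delta_0, \Delta_i \in \oo_K$, $\Delta_0 \ne 0$, and $\Delta_i$ has size $O(2^{(r(m+1)-1)hL})$ for $i \ge 1$. Some conjugate of $\Delta_0$ has absolute value at least $1$, and $c_i$ is equal to all its conjugates. Hence $c_i = O(2^{(r(m+1)-1)hL})$. Therefore
$$
\frac12 \le |\xi'_1| \le \sum_i |c_i| \, |\ell_i(\xi')| = O \left( 2^{r(m+1)hL} \left( 2^{-\tau_2 L} + \epsilon \right) \right) .
$$
By~\eqref{tau}, this is impossible for large $L$.
\end{proof}

\section{Values of polylogarithms} \label{sec5}

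In the next proof the auxiliary functions are obtained by applying the box principle to Taylor coefficients, as in~\cite{Wa}. They are evaluated at many translates of a finite set of points, as in Schneider's method.

\begin{prop} \label{infdim}
For every $w \ge 2$ the space $\el_w$ has infinite dimension over $\Q$.
\end{prop}
\begin{proof}
Suppose the contrary. By~\eqref{bern}, the number $1$ and all the numbers $\Li_w(\varepsilon)$ span a $\Q$-vector space $V_0$ of finite dimension $d$. We put $e = 6d+39$. For an integer $s$ we put
$$
h = s^3 , \quad m = s^{d+1} , \quad r = s^{2d+13} , \quad Q = \lfloor 2^{s/2} s^{-d-6} \rfloor , \quad \delta = Qs ,
$$
$$
\kappa_1 = \lfloor 2^{(s-e)/2-1} \rfloor , \quad \kappa_2 = s^{3d+19} , \quad D_1 = 2^s , \quad D_2 = \sum_{j \le e} \binom{s}{j} .
$$
We fix $s$ so large that $s \ge 13$, $\kappa_1, \kappa_2 \ge 11$, $(s+1)^d \le m$, $7ws^2+s+11 \le h$,
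\begin{equation} \label{ineq}
2\kappa_1^2 < 2^{s-e} , \qquad 2\kappa_2^2 < D_2 \le Q^2/16 , \qquad 16 D_1/Q^2 \le r ,
\end{equation}
and the numbers $\tau_{\nu} = \kappa_{\nu} - h$ satisfy~\eqref{tau}. The last condition holds for large $s$ because $\delta m h \le 2^{s/2}/s$ and $r(m+1)h \le 2s^{3d+17}$. From now on $L$ is an integer which is large with respect to $s$. We use the notation of \S~\ref{sec4}.

\medskip
{\em Step 1: auxiliary functions.}
Let $g_i(z) = \zeta(w, z+i/s)$ for $0 \le i < s$. For $\nu = 1,2$ we consider polynomials
$$
P(z,X) = \sum_{I} \sum_{0 \le l < L} a_{I,l} \binom{z}{l} X_I , \qquad a_{I,l} \in \Z , \quad |a_{I,l}| < 2^L ,
$$
where $I$ is arbitrary for $\nu = 1$, and $|I| \le e$ for $\nu = 2$. There are $D_{\nu} L$ coefficients. We put $f_P(z) = P(z,g(z))$. On the disc $|z-4L| \le 3L$ we have $|g_i| \le 1$ and $|\binom{z}{l}| \le 2^{8L}$, so $|f_P| \le 2^{10L}$. Therefore the expansion of $f_P$ in powers of $(z-4L)/(3L)$ has real coefficients of absolute value at most $2^{10L}$.

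Let $T = \kappa_{\nu} L$. We divide the range of the first $T$ coefficients into at most $2^{2T^2}$ cubes with side $2^{-T}$. Among the $2^{D_{\nu} L^2}$ polynomials with all $a_{I,l} \ge 0$, at least $2^{(D_{\nu} - 2\kappa_{\nu}^2)L^2}$ fall into one cube. Let $\p_{\nu}$ be the set of their differences. Summing the Taylor series, we obtain for $P \in \p_{\nu}$
\begin{equation} \label{small}
|f_P(z)| \le 2^{1-T} + 2^{10L+1-T} \le 2^{(11-\kappa_{\nu})L} \qquad \mbox{if} \quad |z-4L| \le 3L/2 .
\end{equation}

An affine subspace of dimension $j$ contains at most $2^{jL}$ points with coordinates in $\{0,\ldots,2^L-1\}$. Hence $\p_{\nu}$ spans a space of dimension at least $(D_{\nu} - 2\kappa_{\nu}^2)L$ over $\C$. A $\C(z)$-subspace of $\M$ of dimension $j$ projects injectively to some $j$ coordinates, so its polynomial elements of degree less than $L$ in $z$ form a space of dimension at most $jL$ over $\C$. Thus the $\C(z)$-span of $\p_{\nu}$ has dimension at least $D_{\nu} - 2\kappa_{\nu}^2$.

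\medskip
{\em Step 2: the choice of a point.}
Let $\N_{\nu}$ be the $\C(z)$-span of the elements $\sigma^t P$, where $P \in \p_{\nu}$ and $0 \le t < 2^s$. Since $\dim \M = 2^s$, this space is stable under $\sigma$. From step~1, inequalities~\eqref{ineq} and lemma~\ref{module} we have
\begin{equation} \label{incl}
\M_e \subset \N_1 , \qquad 1 \in \N_2 \subset \M_e .
\end{equation}

Let $q(z) = \prod_{i<s} \prod_{t<2^s} (z+t+i/s)^w$. By~\eqref{shift}, the coordinates of $q \, \sigma^t P$ are polynomials in $z$ of degree at most $2L$. We choose a basis of $\N_{\nu}$ among these elements, and a non-zero maximal minor $\Delta_{\nu}(z)$ of the matrix of this basis. Then $\deg \Delta_{\nu} \le 2 D_{\nu} L$.

Consider the points $\alpha + j$, where $\alpha \in (0,1]$ is a rational number with denominator at most $Q$, and $j$ is an integer with $4L \le j < 5L$. There are at least $Q^2 L/4$ such points. By~\eqref{ineq}, at least $Q^2 L/8$ of them are not zeros of $\Delta_2$. Among the latter there is a point $z_0 = \alpha + j$ with
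$$
\ord_{z_0} \Delta_1 \le 16 D_1/Q^2 \le r .
$$
The set of possible $\alpha$ is finite and does not depend on $L$. So we keep an infinite set of values of $L$ for which $\alpha$ is the same.

The values at $z_0$ of those elements of $\N_{\nu}$ which are regular at $z_0$ form a complex vector space of dimension $\dim \N_{\nu}$. In this space the polynomials $(\sigma^t P)(z_0,X)$ span a subspace of codimension at most $\ord_{z_0} \Delta_{\nu}$. Indeed, if the rank of a polynomial matrix with independent rows drops by $c$ at $z_0$, then all its maximal minors vanish there to order at least $c$.

Let $E$ be the $\Q$-span of the $X_I$ with $|I| \le e$. By~\eqref{shift}, one and the same translation of the variables $X$ by a rational vector takes every $(\sigma^t P)(z_0,X)$ to $(\sigma^{j+t} P)(\alpha,X)$. This translation preserves $E$ and $1$. We put
$$
\A'_{\nu} = \left\{ (\sigma^{j+t} P)(\alpha,X) \; : \; P \in \p_{\nu} , \ 0 \le t < 2^s \right\} \subset \Q[X] .
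$$
Now~\eqref{incl} shows that the span of $\A'_1$ meets $E$ in codimension at most $r$, that $\A'_2 \subset E$, and that the span of $\A'_2$ contains $1$.

\medskip
{\em Step 3: estimates.}
We regard a linear combination of the $X_I$ as a linear form, and we evaluate it at the vector $\xi$ with coordinates $\xi_I = \prod_{i \in I} g_i(\alpha)$. The sets $I$ are ordered by increasing cardinality, so the first coordinate of $\xi$ is $1$. Let $N \le Q$ be the denominator of $\alpha$ and $K = \Q(\mu_{Ns})$. Then $[K:\Q] \le \delta$. By~\eqref{hur}, every $g_i(\alpha)$ lies in $K \cdot V_0$. Hence the coordinates of $\xi$ span a space of dimension at most $(s+1)^d \le m$ over $K$.

Let $J = j+t$. Then $J \le 6L$ and $|\alpha + J - 4L| \le 3L/2$. By~\eqref{hur} and~\eqref{shift}, the value of the form $(\sigma^J P)(\alpha,X)$ at $\xi$ is $f_P(\alpha+J)$, which satisfies~\eqref{small}. The sums in~\eqref{shift} are bounded at $z = \alpha$ independently of $J$, so the coefficients of this form have absolute value at most $2^{10L}$.

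The denominator of $\binom{\alpha+J}{l}$ divides $N^{2L}$, and $N^{2L} \le 2^{sL}$. The denominator of $\alpha + i/s$ is at most $Qs \le 2^{s/2}$. By lemma~\ref{denom}, each of the $s$ sums in~\eqref{shift} has at $z = \alpha$ a denominator not exceeding
$$
\left( (6L+1) \, 2^{6(s+2)L} \right)^w \le 2^{7wsL} .
$$
Since $P$ has degree at most one in each $X_i$, the form becomes integral after multiplication by a positive integer not exceeding $2^{(7ws^2+s)L}$.

We clear the denominators in $\A'_{\nu}$ in this way. We obtain sets $\A_{\nu}$ of integral forms whose coefficients are at most $2^{hL}$ and whose values at $\xi$ are at most $2^{(h-\kappa_{\nu})L} = 2^{-\tau_{\nu} L}$ in absolute value. By step~2, these sets have all the properties listed in lemma~\ref{forms}, for infinitely many $L$. This contradiction completes the proof.
\end{proof}

\begin{nt}
A conjecture of J.~Milnor~\cite{Mi} predicts all the rational linear relations between the numbers $\Cl_w(\varepsilon)$. The closest result known to us is due to L.~Lai~\cite{La}: the dimension of the $\Q$-span of the numbers $\zeta(w,a/N) - (-1)^w \zeta(w,1-a/N)$ grows at least logarithmically in $N$. This does not give proposition~\ref{infdim}, since the coefficients in~\eqref{hur} lie in a field of degree $\varphi(N)$.
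\end{nt}

\section{Discontinuous invariants} \label{sec6}

We put $w = n+1$. In case~(C) let $G = SL_w(\C)$ and $\mathbb{P} = \C P^n$. In case~(R) let $G = SL_w(\R)$ and $\mathbb{P} = \R P^n$; here $w$ is odd. Let $S \subset G$ be the subgroup of upper triangular matrices with positive diagonal entries. It is contractible, and $G/S$ is diffeomorphic to the maximal compact subgroup $SU(w)$ or $SO(w)$. The first column of a matrix defines an equivariant submersion $G/S \to \mathbb{P}$.

We use the classical construction of foliations from flat bundles (see~\cite{KT}). Let $B$ be a closed connected oriented real analytic manifold with universal covering $\widetilde{B}$, and let $\rho : \pi_1(B) \to G$ be a homomorphism. We put
$$
Y = (\widetilde{B} \times G)/\pi_1(B) , \qquad M = Y/S ,
$$
where $\pi_1(B)$ acts on $G$ by left translations. Then $M$ is a closed orientable manifold with a projection $p : M \to B$. The submersion $\widetilde{B} \times G/S \to \mathbb{P}$ defines a transversely projective foliation on $M$. It is transversely holomorphic in case~(C) and real analytic in case~(R).

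The entries $\omega_{ij}$ of the Maurer--Cartan form descend to $Y$. The forms $\omega_{21}, \ldots, \omega_{w1}$ trivialize the conormal bundle of the lifted foliation on $Y$. The map $Y \to M$ has contractible fibres, so it is a homotopy equivalence and has a smooth section. This section gives a trivialization of the normal bundle on $M$.

\begin{prop} \label{class}
The foliated manifold $M$ has the following properties.
\begin{enumerate}
\item The map $p_* : H_*(M,\Q) \to H_*(B,\Q)$ is surjective.
\item We have $\gamma = c \cdot p^* \rho^* b_w$, where $c \in \R^*$ depends only on $n$ and on the case {\rm (C)} or {\rm (R)}.
\end{enumerate}
\end{prop}
\begin{proof}
The rational cohomology of the topological space $G$ is generated by classes which transgress to the Chern classes in case~(C), and to the Pontryagin classes in case~(R). (There is no Euler class, because $w$ is odd.) These characteristic classes vanish for the flat bundle $Y \to B$. Hence the Leray--Hirsch theorem applies, and the first statement follows.

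Let $\Omega = \omega_{21} \wedge \ldots \wedge \omega_{w1}$ and $\theta = \omega_{11}$. From $d\omega = -\omega \wedge \omega$ and $\tr \omega = 0$ we obtain
$$
d\Omega = \Big( n \, \omega_{11} - \sum_{i \ge 2} \omega_{ii} \Big) \wedge \Omega = w \, \theta \wedge \Omega .
$$
So we can take $\eta = w\theta$.

Restriction to $SU(w)$ identifies the holomorphic left-invariant forms on $SL_w(\C)$ with the complex-valued left-invariant forms on $SU(w)$. On $SU(w)$ we have $\theta = \sum \overline{z}_i \, dz_i$, where $z$ is the first column of a matrix. Therefore $\theta \wedge (d\theta)^n$ is the pullback of a non-zero multiple of the volume form of $S^{2w-1}$. Its class is a non-zero primitive element of $H^{2w-1}(SU(w),\C)$, and the space of such primitive elements is spanned by the class of $\tr(\omega^{2w-1})$. Both forms are cochains of the Lie algebra $\mathfrak{sl}_w(\Q)$. Hence
$$
\theta \wedge (d\theta)^n = \lambda \, \tr(\omega^{2w-1}) + d\psi = \lambda \, i^{w-1} \Phi_w + d\psi
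$$
for some $\lambda \in \Q^*$ and some rational cochain $\psi$. This identity holds on $Y$ in both cases.

In case~(R) we have $i^{w-1} = \pm 1$, the form $\Phi_w$ is real, and $\gamma = \pm w^w \lambda \, [\re \Phi_w]$ on $Y$. In case~(C) we obtain $\gamma = -(2\pi)^{-w} w^w \lambda \, [\re \Phi_w]$. By the definition of $b_w$ in \S~\ref{sec3}, the class $[\re \Phi_w]$ on $Y$ is the pullback of $\rho^* b_w$. This proves the second statement.
\end{proof}

We put $V = c \, c_w \, \el_w \subset \R$, where $c_w$ is the constant from~\eqref{beil}.

\begin{Th}[Non-triviality of discontinuous invariants] \label{th1}
We consider case {\rm (C)} with any $n \ge 1$, or case {\rm (R)} with any even $n \ge 2$. Let $k \ge 1$.
\begin{itemize}
\item[1)] For any $v_1, \ldots, v_k \in V$ there are a closed manifold $M$, a transversely projective foliation of codimension $n$ on $M$ with trivialized normal bundle, and a class $y \in H_{(2n+1)k}(M,\Q)$ such that
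$$
\gamma^k(y) = v_1 \wedge \ldots \wedge v_k .
$$
\item[2)] The image of $\gamma^k : H_{(2n+1)k}(B\overline{\Gamma},\Q) \to \Lambda^k \R$ contains $\Lambda^k V$ and has infinite dimension over $\Q$. In particular, $\gamma^k \ne 0$.
\end{itemize}
\end{Th}
\begin{proof}
Let $r_i = v_i/c$. By~\eqref{beil}, all the numbers $r_i$ lie in $R_w(F)$ for one field $F$. In case~(C) this is a cyclotomic field $\Q(\mu_N)$ with $N \ge 3$, and in case~(R) it is the maximal real subfield of such a field. Proposition~\ref{cycles} gives a class $z \in H_{(2n+1)k}(SL_w(F),\Q)$ with $b_w^k(z) = r_1 \wedge \ldots \wedge r_k$.

By Thom's theorem on the realization of rational homology classes, there are a closed oriented manifold $B$ and a homomorphism $\rho : \pi_1(B) \to SL_w(F) \subset G$ such that $z = a \, \rho_*[B]$ for some $a \in \Q$. Taking connected sums, we may assume that $B$ is connected, and we give $B$ a real analytic structure. Let $M$ be the foliated manifold constructed from $\rho$. By proposition~\ref{class}, there is a class $y$ with $p_* y = a[B]$, and
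$$
\gamma^k(y) = (c \, b_w)^k(z) = (c r_1) \wedge \ldots \wedge (c r_k) .
$$
The last equality holds because multiplication by $c$ is a $\Q$-linear endomorphism of $\R$, and~\eqref{disc} is natural with respect to such endomorphisms. This proves the first statement.

The second statement follows from the first one by means of the classifying maps $M \to B\overline{\Gamma}$, since $V$ has infinite dimension by proposition~\ref{infdim}.
\end{proof}

\begin{cor} \label{cor}
Let $n \ge 2$ be even, and let $\mathcal{D}$ be the discrete group of orientation-preserving real analytic diffeomorphisms of $S^n$. Then $H_{(2n+1)k}(\mathcal{D},\Q)$ has infinite dimension for every $k \ge 1$.
\end{cor}
\begin{proof}
Let $\pi$ be the universal flat $S^n$-bundle over $B\mathcal{D}$, let $\chi$ be its vertical Euler class, and let $\gamma$ be the Godbillon--Vey class of its horizontal foliation. Integration along the fibre gives a class $\beta = \pi_!(\chi \cup \gamma) \in H^{2n+1}(\mathcal{D},\R)$. The group $SL_w(\R)$ embeds into $\mathcal{D}$ through its action on rays. By~\eqref{beil} and propositions~\ref{cycles} and~\ref{infdim}, it is enough to show that $\beta$ restricts to $2c \, b_w$ on this subgroup. By Thom's theorem we can check this on the pairs $(B,\rho)$ considered above.

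The real cohomology of the sphere bundle over $B$ is a free module over $H^*(B,\R)$ with basis $1, \chi$. So $\gamma = \pi^* a + \chi \cup \pi^* a'$ for some classes $a$ and $a'$. The manifold $M$ maps to the sphere bundle compatibly with the foliations, and $\chi$ vanishes on $M$. Hence proposition~\ref{class} gives $a = c \, \rho^* b_w$. The class $\chi^2$ is a Pontryagin class pulled back from $B$, so $\pi_!(\chi^2) = 0$. Since $\pi_!(\chi) = 2$, we obtain $\rho^* \beta = 2a$, as required.
\end{proof}

\begin{nt}
The map $\im : \C \to \R$ is $\Q$-linear. Therefore in case~(C) the theorem also gives the non-vanishing of all the discontinuous invariants of the Bott class itself, with values in $\Lambda^k_{\Q} \C$. For $k = 2$ the projection of this invariant to $\Lambda^2_{\R} \C$ is an ordinary characteristic class, namely twice the product of the real and the imaginary parts of the Bott class. There is no such projection for $k \ge 3$, or for the imaginary part alone when $k \ge 2$.
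\end{nt}

\begin{nt}
For $k = 1$ more is known: the classes vary continuously, by the examples of Bott~\cite{Bt}, Thurston~\cite{Th} and Heitsch~\cite{He}. For real analytic foliations of codimension one, Kitano, Mitsumatsu and Morita~\cite{KMM} proved that the Godbillon--Vey homomorphism on $H_3$ is a split surjection. For $k \ge 2$, Morita~\cite{Mo} obtained non-vanishing results for the analogous invariants of groups of smooth diffeomorphisms, where cycles with disjoint supports can be multiplied. Proposition~\ref{cycles} replaces this multiplication in the analytic and the holomorphic settings.
\end{nt}

\begin{nt}
For odd $n$ the class $b_{n+1}$ vanishes on $SL_{n+1}(\R)$. The Godbillon--Vey class of a real projective foliation is then related to the real part of a Cheeger--Simons class, about whose values proposition~\ref{infdim} says nothing. This is why real foliations of odd codimension are absent from theorem~\ref{th1}.
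\end{nt}

\end{document}
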